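\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title{On the spectral determination of constant curvature for 6-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M_0,g_0)$ be a closed 6-manifold of constant sectional curvature $\kappa$. We prove that every closed Riemannian manifold isospectral to $(M_0,g_0)$ has constant sectional curvature $\kappa$. For $\kappa>0$ this is a theorem of Tanno from 1973, which left the hyperbolic and the flat cases open. In the hyperbolic case the first five heat invariants suffice. We also show that a closed conformally flat locally symmetric 6-manifold with nonnegative scalar curvature is determined up to local isometry by its spectrum.
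\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected smooth Riemannian manifold, and let $\Delta_g\ge 0$ be its Laplace-Beltrami operator on functions. We list the eigenvalues with multiplicity,
\[
\mathrm{Spec}(\Delta_g):\quad 0=\lambda_0<\lambda_1\le\lambda_2\le\cdots,
\]
and call two manifolds isospectral if their lists agree. The spectrum determines the dimension, the volume and the total scalar curvature. It does not determine the metric, even among flat manifolds \cite{Mil} or hyperbolic manifolds \cite{Vig}. In those examples the two metrics are at least locally isometric. This leads to one of the oldest questions of the subject: if a manifold is isospectral to one of constant sectional curvature, must it have constant sectional curvature?

The answer is yes in dimensions $n\le 5$, by the work of M.~Berger (see \cite{BGM}), T.~Sakai \cite{Sak} and S.~Tanno \cite{Tan1}. In every dimension it is yes for metrics close to the given one: see \cite{Tan2} for positive curvature, \cite{Kuw} for flat metrics and \cite{Sha} for hyperbolic metrics. It is also yes if one knows the spectra on differential forms as well \cite{Pat}.

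The proof for $n\le 5$ uses the heat invariants $a_0,a_1,a_2$. The traceless Ricci tensor enters $a_2$ with a coefficient proportional to $6-n$, so in dimension six it disappears. Tanno \cite{Tan1} showed that in this dimension $a_0,a_1,a_2$ still force the metric to be conformally flat with constant scalar curvature. Using $a_3$, he then settled the case of positive curvature. For negative curvature his identity has the wrong sign. For zero curvature it leaves a second possibility, the quotients of $S^3\times H^3$, whose heat invariants $a_k$ vanish for all $k\geq 1$. As far as we know, both cases have stayed open. In particular, \cite{GSS} records as an open question whether a flat torus can be isospectral to a non-flat manifold.

Our approach has a parallel in the work of X.~Liu and Z.~Wang \cite{LW} on isospectral conformal metrics on 4-manifolds, which builds on \cite{ChX}. There the Weyl tensor and the oscillation of the scalar curvature are controlled first. One then turns to the next heat invariant and shows that its terms of highest order absorb all the others. In \cite{LW} the absorption uses the Sobolev inequality and needs two smallness assumptions. In dimension six the spectrum makes the same two quantities vanish. We use this to replace the Sobolev inequality by exact identities, and we carry out the absorption one order higher, in $a_4$.

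Our main theorem is the following.

\begin{theorem}\label{mainthm}
Let $(M_0,g_0)$ be a closed 6-manifold of constant sectional curvature $\kappa\in\mathbb R$. Then every closed Riemannian manifold $(M,g)$ isospectral to $(M_0,g_0)$ has constant sectional curvature $\kappa$. If $\kappa\ne0$, it is enough to assume that $\dim M=6$ and that $a_k(g)=a_k(g_0)$ for $0\le k\le 4$.
\end{theorem}

\begin{remark}
Nothing is assumed about the topology, the orientability or the curvature of $(M,g)$. We do not settle the question in any dimension $n\ge7$, where $a_2$ is indefinite.
\end{remark}

There are only finitely many hyperbolic 6-manifolds of a given volume \cite{Wan}, and only finitely many flat manifolds with a given spectrum \cite{Sun}. So the isospectral compactness problem has a strong answer for these spectra.

\begin{corollary}
Up to isometry, only finitely many closed Riemannian manifolds are isospectral to a given closed 6-manifold of constant curvature.
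\end{corollary}

We now describe the proof. Let $g$ be conformally flat with constant scalar curvature $30\kappa$. Let $A$ be one quarter of its traceless Ricci tensor, let $Q$ be the traceless part of $A^2$, and let $b_k$ be the heat invariants of the conformal Laplacian. We will show that
\begin{equation}\label{key}
4725\,b_4-15120\,\kappa\, b_3+1035\,\kappa^4b_0=\int_M\left(24\,|Q-3\kappa A|^2+168\,\kappa^2|A|^2\right)dv_g .
\end{equation}
The left side is a spectral invariant, so (\ref{key}) proves the theorem for $\kappa\neq0$. When $\kappa=0$ we rule out $S^3\times H^3$ by looking at the heat trace at complex times. A companion of (\ref{key}) gives our second result.

\begin{theorem}\label{mainthm2}
Let $(M_0,g_0)$ be a closed, conformally flat, locally symmetric 6-manifold with nonnegative scalar curvature. Then every closed Riemannian manifold isospectral to $(M_0,g_0)$ is locally isometric to it.
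\end{theorem}

Besides flat and spherical manifolds, this covers the compact quotients of $S^5\times\mathbb R$, $S^4\times H^2$ and $S^3\times H^3$, where the curved factors have curvatures $c$ and $-c$.

The general formula for $a_4$ is known \cite{ABO}, \cite{Avr}, but it is long and we do not use it. We follow Gilkey's method \cite{Gil}: we first reduce $b_3$ and $b_4$ to a few integrals with universal coefficients, and then find the coefficients from examples. The reduction is in section 3 and the computation is in the appendix. Section 4 proves theorem \ref{mainthm} for $\kappa\ne0$. Section 5 treats the heat trace at complex times. In section 6 we prove theorem \ref{mainthm2}, which contains the flat case of theorem \ref{mainthm}.

\section{Preliminaries}

From now on $M$ is a closed 6-manifold. We write $S$ for the scalar curvature and $W$ for the Weyl tensor. Integrals are over $M$ with respect to $dv_g$ unless stated otherwise.

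\subsection{Heat invariants}

Let $L=\Delta_g+S/5$ be the conformal Laplacian. As $t\to0$,
\[
\Tr e^{-t\Delta_g}\sim(4\pi t)^{-3}\sum_{k\ge0}a_kt^k,\qquad \Tr e^{-tL}\sim(4\pi t)^{-3}\sum_{k\ge0}b_kt^k .
\]
Each of $a_k$ and $b_k$ is the integral of a universal linear combination of complete contractions of the curvature tensor $R$ and its covariant derivatives \cite{Gil}. These contractions have weight $2k$, where $\nabla^jR$ has weight $j+2$. The expansions may be differentiated in $t$, and in any smooth parameter of the metric. One has $a_0=b_0=\Vol(M)$, $6a_1=\int S$, and
\[
360\,a_2=\int\left(5S^2-2|Ric|^2+2|R|^2\right)=\int\Big(2|W|^2+\frac{24}5S^2\Big),
\]
where the second equality is special to dimension six.

\begin{lemma}[Tanno \cite{Tan1}]\label{tanno}
Suppose $(M_0,g_0)$ is conformally flat with constant scalar curvature $30\kappa$, and $a_k(g)=a_k(g_0)$ for $0\le k\le m$, where $m\ge2$. Then $g$ is conformally flat with constant scalar curvature $30\kappa$, and $b_k(g)=b_k(g_0)$ for $0\le k\le m$.
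\end{lemma}

\begin{proof}
Let $\bar S=6a_1/a_0$. The quantity
\[
360\,a_2-\frac{24}5\bar S^2a_0=\int\Big(2|W|^2+\frac{24}5(S-\bar S)^2\Big)
\]
vanishes for $g_0$, hence for $g$. So $W=0$ and $S=\bar S=30\kappa$. For both metrics we then have $\Tr e^{-tL}=e^{-6\kappa t}\Tr e^{-t\Delta}$, which gives the last claim.
\end{proof}

\subsection{Conformally flat metrics}

Let $P=\frac14(Ric-\frac S{10}g)$ be the Schouten tensor. We identify symmetric 2-tensors with endomorphisms, and we write $B^\circ$ for the traceless part of $B$. Put
\[
\kappa=\frac S{30},\qquad A=P-\frac\kappa2g=\frac14Ric^\circ,\qquad Q=(A^2)^\circ,\qquad N=Q+\kappa A=(P^2)^\circ .
\]
In general $\kappa$ is a function. Note that $\langle Q,A\rangle=\tr A^3$.

Suppose $W=0$. Then $R$ is the Kulkarni-Nomizu product of $P$ and $g$. If $e_1,\dots,e_6$ is an orthonormal eigenbasis of $P$ with eigenvalues $\pi_1,\dots,\pi_6$, the plane $e_i\wedge e_j$ has curvature $\pi_i+\pi_j$. So $g$ has constant curvature exactly when $A=0$. By the Bianchi identity $\nabla P$ is totally symmetric. If in addition $\kappa$ is constant, then $\nabla A$ is totally symmetric and trace free.

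\subsection{Conformal change of metric}

Under the change $g_u=e^{2u}g$ the volume form is multiplied by $e^{6u}$, and as a covariant tensor
\begin{equation}\label{confP}
P_{g_u}=P-\nabla^2u+du\otimes du-\tfrac12|du|^2g .
\end{equation}
The conformal Laplacian of $g_u$ is unitarily equivalent to $e^{-u}Le^{-u}$ on $L^2(M,dv_g)$.

Fix $u\not\equiv0$. For a functional $F$ of the metric, we write $[F]_2$ for the coefficient of $\varepsilon^2$ in $F(e^{2\varepsilon u}g)$, divided by $\|u\|^2_{L^2}$. The first variation in the next proof is that of \cite{BrO} and \cite{PaR}, where it is used to show that $b_3$ is a conformal invariant. Second variations of this kind were studied in \cite{Mor}.

\begin{lemma}\label{hessian}
Let $g$ be locally homogeneous, with $e^{-tL}(x,x)\sim(4\pi t)^{-3}\sum p_kt^k$. Suppose that
\[
T(t):=\int_0^1\Tr\left(u\,e^{-stL}u\,e^{-(1-s)tL}\right)ds\sim(4\pi t)^{-3}\|u\|^2_{L^2}\sum_{k\ge0}T_kt^k .
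\]
Then $[b_3]_2=0$ and $[b_4]_2=4T_4-2p_4$.
\end{lemma}

\begin{proof}
Let $L_\varepsilon=e^{-\varepsilon u}Le^{-\varepsilon u}$. Since $\partial_\varepsilon L_\varepsilon=-(uL_\varepsilon+L_\varepsilon u)$,
\[
\partial_\varepsilon\Tr e^{-tL_\varepsilon}=-2t\,\partial_t\Tr(u\,e^{-tL_\varepsilon}).
\]
Put $G(s,s')=\Tr(ue^{-sL}ue^{-s'L})$, so that $tT(t)=\int_0^tG(s,t-s)\,ds$. By Duhamel's formula,
\[
\partial_\varepsilon\big|_{\varepsilon=0}\Tr(ue^{-tL_\varepsilon})=-\int_0^t(\partial_sG+\partial_{s'}G)(s,t-s)\,ds=2\Tr(u^2e^{-tL})-2\partial_t(tT).
\]
So the coefficient of $\varepsilon^2$ in $\Tr e^{-tL_\varepsilon}$ is
\[
2t\,\partial_t\left(\partial_t(tT)-\Tr(u^2e^{-tL})\right).
\]
Comparing coefficients of $t^{k-3}$ gives $[b_k]_2=2(k-3)\left((k-2)T_k-p_k\right)$.
\end{proof}

\section{Some integral identities}

We begin with the standard Bochner formula for Codazzi tensors.

\begin{lemma}\label{bochner}
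Suppose $W=0$ and $\kappa$ is constant. Then
\begin{equation}\label{boch}
\int|\nabla A|^2=-6\int\langle N,A\rangle=-6\int\left(\tr A^3+\kappa|A|^2\right).
\end{equation}
Moreover $\nabla A=0$ if and only if $N=0$. In that case either $g$ has constant curvature, or its universal cover is $S^p\times H^{6-p}$ with $1\le p\le5$. Here the factors have curvatures $c$ and $-c$ for some $c>0$, and a factor of dimension one is a line.
\end{lemma}

\begin{proof}
The tensor $\nabla A$ is symmetric and $A$ is divergence free. So integration by parts and the Ricci identity give
\[
\int|\nabla A|^2=\int\nabla_kA_{ij}\nabla_iA_{kj}=-\frac12\int\sum_{i,j}(\pi_i+\pi_j)(\pi_i-\pi_j)^2 .
\]
Substituting $\pi_i=\frac\kappa2+A_{ii}$ and using $\tr A=0$ gives (\ref{boch}). In particular $N=0$ implies $\nabla A=0$.

Conversely, if $\nabla A=0$, the Ricci identity gives $(\pi_i+\pi_j)(\pi_i-\pi_j)=0$ for all $i,j$. So $P^2$ is a multiple of the identity, that is, $N=0$. Then $P$ is parallel with eigenvalues $\pm c/2$ for a constant $c\ge0$, and the last claim follows from the de Rham decomposition.
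\end{proof}

By a natural vector field we mean a universal linear combination of contractions of $R$ and its covariant derivatives with one free index. Each term contains an odd number of derivatives, so such a field vanishes when $\nabla R=0$. We call an integral \emph{negligible} if it has the form $\int\langle\n\kappa,Y\rangle$ with $Y$ natural, and we write $\equiv$ for equality modulo negligible integrals.

\begin{lemma}\label{reduction}
There are universal constants $\alpha_i,\beta_i$ such that, for every closed 6-manifold with $W=0$,
\begin{subequations}\label{ansatz}
\begin{align}
189\,b_3&\equiv\int\left(\alpha_1\kappa^3+\alpha_2\kappa|A|^2+\alpha_3\langle N,A\rangle\right),\label{ansatz3}\\
4725\,b_4&\equiv\int\left(\beta_1\kappa^4+\beta_2\kappa^2|A|^2+\beta_3\kappa\langle N,A\rangle+\beta_4|N|^2+\beta_5|A|^4\right).\label{ansatz4}
\end{align}
\end{subequations}
The scalar curvature is not assumed to be constant here.
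\end{lemma}

\begin{proof}
Since $W=0$, the integrand of $b_k$ is a universal combination of complete contractions of factors $\nabla^j\kappa$ and $\nabla^jA$, of total weight $2k\le8$. A term with a differentiated factor $\kappa$ is negligible, by integration by parts. We show that any other term with $d>0$ derivatives is, modulo negligible integrals, a combination of terms with fewer derivatives.

The tensor $\nabla A$ is symmetric up to terms in $\nabla\kappa$. Commuting two derivatives replaces them by a factor $\kappa$ or $A$. So, modulo the allowed errors, each factor $\nabla^jA$ is totally symmetric. If two indices of one such factor are contracted with each other, we may move them onto $A$, and the term drops out because $\tr A=0$. It remains to treat terms without such a contraction. These have at least two factors involving $A$, and by weight they have at most three.

If there are two, the term is a power of $\kappa$ times $|\nabla^jA|^2$ with $j\ge1$. One integration by parts produces a contraction inside one factor.

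If there are three, then $k=4$ and $d=2$. After integrating by parts we may assume that the factors are $A$, $\nabla A$ and $\nabla A$. Up to symmetry the only contraction left is
\[
\int A_{ij}\nabla_kA_{jl}\nabla_kA_{il}=-\frac12\int(A^2)_{il}\nabla_k\nabla_kA_{il},
\]
which again has a contraction inside one factor.

By induction on $d$ we are left with polynomials in $\kappa$ and the traces of powers of $A$. In weight 6 these are spanned by $\kappa^3$, $\kappa|A|^2$ and $\tr A^3$. In weight 8 they are spanned by $\kappa^4$, $\kappa^2|A|^2$, $\kappa\tr A^3$, $\tr A^4$ and $|A|^4$. Since
\[
\langle N,A\rangle=\tr A^3+\kappa|A|^2,\qquad |N|^2=\tr A^4-\tfrac16|A|^4+2\kappa\tr A^3+\kappa^2|A|^2,
\]
the integrands in (\ref{ansatz}) have the same span.
\end{proof}

The proof of the next proposition is in the appendix.

\begin{proposition}\label{coeff}
The constants in lemma \ref{reduction} are
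\[
(\alpha_1,\alpha_2,\alpha_3)=(15,-8,2),\qquad(\beta_1,\dots,\beta_5)=(165,-88,-32,24,0).
\]
\end{proposition}

As a consequence we get the two identities that we need.

\begin{proposition}\label{identities}
Suppose $W=0$ and $\kappa$ is constant. Then (\ref{key}) holds, and
\begin{equation}\label{key2}
4725\,b_4-2079\,\kappa\,b_3=\int\left(24\,|N|^2+9\kappa\,|\nabla A|^2\right).
\end{equation}
\end{proposition}

\begin{proof}
Negligible integrals vanish when $\kappa$ is constant. Substituting $N=Q+\kappa A$ in (\ref{ansatz}), we get
\begin{subequations}\label{b3b4}
\begin{align}
189\,b_3&=\int\left(15\kappa^3-6\kappa|A|^2+2\tr A^3\right),\label{b3}\\
4725\,b_4&=\int\left(165\kappa^4-96\kappa^2|A|^2+16\kappa\tr A^3+24|Q|^2\right).\label{b4}
\end{align}
\end{subequations}
Subtracting $80\kappa$ times (\ref{b3}) from (\ref{b4}) gives
\[
4725\,b_4-15120\,\kappa b_3+1035\,\kappa^4b_0=\int\left(24|Q|^2-144\kappa\tr A^3+384\kappa^2|A|^2\right).
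\]
This is (\ref{key}), because $24|Q-3\kappa A|^2=24|Q|^2-144\kappa\tr A^3+216\kappa^2|A|^2$. Subtracting $11\kappa$ times (\ref{b3}) instead gives
\begin{align*}
4725\,b_4-2079\,\kappa b_3&=\int\left(24|Q|^2-6\kappa\tr A^3-30\kappa^2|A|^2\right)\\
&=\int\left(24|N|^2-54\kappa\langle N,A\rangle\right),
\end{align*}
and (\ref{key2}) follows from (\ref{boch}).
\end{proof}

\section{The proof of theorem \ref{mainthm} under the condition $\kappa\ne0$}

\begin{proof}[Proof of theorem \ref{mainthm} for $\kappa\ne0$]
Isospectral manifolds have the same dimension and the same heat invariants. So we only assume that $\dim M=6$ and $a_k(g)=a_k(g_0)$ for $0\le k\le4$.

By lemma \ref{tanno}, $g$ is conformally flat with constant scalar curvature $30\kappa$, and $b_k(g)=b_k(g_0)$ for $0\le k\le4$. Hence (\ref{key}) applies to both metrics, and its left side takes the same value for both. For $g_0$ the right side is zero, since $A=0$. So for $g$ we have
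\[
\int\left(24\,|Q-3\kappa A|^2+168\,\kappa^2|A|^2\right)=0 .
\]
As $\kappa\ne0$, this gives $A=0$. So $g$ has constant curvature $\kappa$.
\end{proof}

\begin{remark}
One can see here why $a_3$ is enough when $\kappa>0$. By (\ref{b3}), equality of the invariants $b_3$ means $\int\tr A^3=3\kappa\int|A|^2$. Then (\ref{boch}) reads
\[
\int|\nabla A|^2=-24\kappa\int|A|^2 .
\]
For $\kappa>0$ this forces $A=0$, which recovers Tanno's theorem. For $\kappa<0$ it gives no contradiction. But by the Cauchy-Schwarz inequality it gives $\int|Q|^2\ge9\kappa^2\int|A|^2$, and this lets the quartic term in (\ref{b4}) absorb the two terms before it.
\end{remark}

\section{The heat trace at complex time}

Heat invariants cannot separate flat manifolds from quotients of $S^3\times H^3$, so we need more of the spectrum. For $\operatorname{Re}w>0$ put
\[
Z(w)=\Tr e^{-\Delta_g/(4w)} .
\]
We fix $w_0>0$, write $w=w_0+iy$, and let $y\to\infty$.

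\begin{proposition}\label{complex}
\begin{enumerate}
\item If $(M,g)$ is flat, then $w^{-4}Z(w)\to0$.
\item Suppose the universal cover of $(M,g)$ is $S^3\times H^3$ with curvatures $c$ and $-c$, and put $\ell_k=\pi k/\sqrt c$. Then there is $\eta\in\{0,1\}$ such that
\begin{equation}\label{trig}
w^{-4}Z(w)=\frac{4\Vol(M)}{\pi^3}\Big(\eta\sum_{k\ge1\ \mathrm{odd}}\ell_k^2e^{-w\ell_k^2}-\sum_{k\ge2\ \mathrm{even}}\ell_k^2e^{-w\ell_k^2}\Big)+o(1).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Gamma$ be the group of deck transformations, $F$ a bounded fundamental domain, and $H$ the heat kernel of the universal cover at time $t=1/(4w)$. Then
\begin{equation}\label{pretrace}
Z(w)=\sum_{\gamma\in\Gamma}\int_FH(x,\gamma x)\,dx .
\end{equation}
This holds for real $w$. It extends to $\operatorname{Re}w>0$ by analyticity and the bounds below.

(1) Here $H(x,\gamma x)=(w/\pi)^3e^{-w|x-\gamma x|^2}$. So $|Z(w)|\le C|w|^3$ on the line $\operatorname{Re}w=w_0$.

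(2) By scaling we may assume $c=1$. For two points of $S^3\times H^3$, let $r\in[0,\pi]$ and $\varrho\ge0$ be their distances in the two factors. The classical heat kernels of $S^3$ and $H^3$ carry factors $e^t$ and $e^{-t}$, which cancel in the product. This gives
\begin{equation}\label{kernel}
H=\Big(\frac w\pi\Big)^3\frac{h(r)}{\sin r}\,\frac{\varrho}{\sinh\varrho}\,e^{-w\varrho^2},\qquad h(r)=\sum_{j\in\mathbb Z}(r+2\pi j)e^{-w(r+2\pi j)^2}.
\end{equation}
The function $h$ vanishes at $0$ and $\pi$. On our line it satisfies $|h|\le C$ and $|h'|\le C|w|$. Therefore
\[
|w^{-4}H|\le Ce^{-w_0\varrho^2},\qquad\text{and}\qquad w^{-4}H\to0\ \text{ if }0<r<\pi .
\]
The number of $\gamma$ with $\varrho(x,\gamma x)\le\rho$ grows at most exponentially in $\rho$, uniformly for $x\in F$. So by dominated convergence we may treat each term of (\ref{pretrace}) separately. Write $\gamma=(\gamma_1,\gamma_2)$, where $\gamma_1\in O(4)$ and $\gamma_2$ is an isometry of $H^3$.

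If $\gamma_1\ne\pm I$, then $0<r(x,\gamma x)<\pi$ for almost every $x$. So the term is $o(w^4)$.

If $\gamma_1=\pm I$ and $\gamma_2\ne I$, then $h(r)/\sin r$ is $O(w)$ and does not depend on $x$. The function $\varrho(x,\gamma x)^2$ is real analytic. It is not constant, since no nontrivial isometry of $H^3$ has constant displacement. So it pushes the volume measure forward to an absolutely continuous measure. By the Riemann-Lebesgue lemma this term is also $o(w^4)$.

There remain the identity and, if it lies in $\Gamma$, the element $(-I,I)$. For these $\varrho=0$, and $h(r)/\sin r$ equals, respectively,
\[
h'(0)=-4w\sum_{k\ge2\ \mathrm{even}}\ell_k^2e^{-w\ell_k^2}+O(1),\qquad -h'(\pi)=4w\sum_{k\ge1\ \mathrm{odd}}\ell_k^2e^{-w\ell_k^2}+O(1).
\]
This proves (\ref{trig}), with $\eta=1$ exactly when $(-I,I)\in\Gamma$.
\end{proof}

\begin{corollary}\label{separate}
A compact quotient of $S^3\times H^3$ with curvatures $c$ and $-c$ is not isospectral to a flat manifold. Two such quotients can be isospectral only if they have the same $c$.
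\end{corollary}

\begin{proof}
The main term in (\ref{trig}) is an absolutely convergent trigonometric series in $y$. Its coefficients are recovered as long-time averages of $w^{-4}Z(w)e^{i\omega y}$, so they are spectral invariants. For a flat manifold all these averages vanish. For a quotient of $S^3\times H^3$ they do not, and the least $\omega$ with a negative average is $4\pi^2/c$.
\end{proof}

\section{Proof of theorem \ref{mainthm2}}

A flat manifold satisfies the hypotheses of theorem \ref{mainthm2}. So the following proof also finishes the proof of theorem \ref{mainthm}.

\begin{proof}[Proof of theorem \ref{mainthm2}]
Let $30\kappa\ge0$ be the scalar curvature of $g_0$, and let $(M,g)$ be isospectral to $(M_0,g_0)$. By lemma \ref{tanno}, $g$ is conformally flat with the same constant scalar curvature, and the two metrics have the same invariants $b_k$.

For $g_0$ we have $\nabla A=0$, hence $N=0$ by lemma \ref{bochner}. So both sides of (\ref{key2}) vanish for $g_0$, and therefore for $g$. Since $\kappa\ge0$, we get $N=0$ for $g$. Thus both metrics belong to the list in lemma \ref{bochner}. If $c/2$ is an eigenvalue of $P$ with multiplicity $p$, and $-c/2$ with multiplicity $6-p$, then
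\[
\kappa=\frac{(p-3)c}3,\qquad|A|^2=\frac32(c^2-\kappa^2).
\]

Suppose $\kappa>0$. Then $p=6$, $5$ or $4$, and correspondingly $|A|^2/\kappa^2=0$, $15/8$ or $12$. By proposition \ref{coeff},
\[
189\,b_3=\left(15\kappa^3-8\kappa|A|^2\right)b_0 .
\]
So the two metrics have the same $|A|^2$. They therefore have the same $p$ and the same $c$, and they are locally isometric.

Suppose $\kappa=0$. Then each of the two manifolds is flat or is covered by $S^3\times H^3$. By corollary \ref{separate}, either both are flat, or both are covered by $S^3\times H^3$ with the same $c$. Again they are locally isometric.
\end{proof}

\begin{remark}
The closed conformally flat locally symmetric 6-manifolds not covered by our theorems are the quotients of $\mathbb R\times H^5$ and $S^2\times H^4$. For these $\kappa<0$, so the two terms on the right of (\ref{key2}) have opposite signs. We do not know whether the conclusion of theorem \ref{mainthm2} holds for them.
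\end{remark}

\section*{Appendix: The proof of proposition \ref{coeff}}
\renewcommand\thesection{A}
\setcounter{equation}{0}
\setcounter{theorem}{0}

\begin{proof}[Proof of proposition \ref{coeff}]
We test (\ref{ansatz}) on three locally symmetric spaces, and then on conformal deformations of two of them. All curved factors have curvature $\pm1$, and $\Sigma$ denotes a closed hyperbolic 3-manifold. The proof has three steps.
\begin{itemize}
\item Step I: $\alpha_1=15$, $\alpha_2=-8$, $\beta_1=165$, $\beta_2=-88$ and $\beta_5=0$.
\item Step I\!I: $\beta_4=24$.
\item Step I\!I\!I: $\alpha_3=2$ and $\beta_3=-32$.
\end{itemize}

\medskip
\noindent\underline{Proof of Step I}. On each of the following spaces $N=0$ and the negligible integrals vanish. We need the series $p(t)=\sum p_kt^k$ of lemma \ref{hessian}, for which $b_k=p_k\Vol(M)$.

On $S^6$ we have $\kappa=1$ and $A=0$. The eigenvalues of $L$ are $\nu^2-\frac14$ for $\nu\in\frac12+\mathbb Z_{\ge0}$, with multiplicities $\frac1{60}(\nu^5-\frac52\nu^3+\frac9{16}\nu)$. We use the Euler-Maclaurin expansion
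\[
\sum_\nu\nu^{2j+1}e^{-t\nu^2}\sim\frac{j!}{2t^{j+1}}+\sum_{i\ge0}\frac{(-t)^i}{i!}\,\zeta\big(-2i-2j-1,\tfrac12\big).
\]
The Hurwitz zeta values at $-1,-3,-5,-7$ are $\frac1{24}$, $-\frac7{960}$, $\frac{31}{8064}$ and $-\frac{127}{30720}$. This gives
\begin{align*}
p(t)&=e^{t/4}\Big(1-\frac54t+\frac9{32}t^2+\frac{367}{8064}t^3+\frac{11513}{645120}t^4+\cdots\Big)\\
&=1-t+\frac5{63}t^3+\frac{11}{315}t^4+\cdots.
\end{align*}
Hence $\alpha_1=15$ and $\beta_1=165$.

On $S^3\times\Sigma$ we have $\kappa=0$ and $|A|^2=\frac32$, and $p(t)=1$ by (\ref{kernel}). Hence $\beta_5=0$.

On $S^1\times S^5$ we have $\kappa=\frac23$ and $|A|^2=\frac56$. Here $L=\Delta_{S^1}+\Delta_{S^5}+4$. The operator $\Delta_{S^5}+4$ has eigenvalues $\nu^2$ for integers $\nu\ge2$, with multiplicities $\frac1{12}(\nu^4-\nu^2)$. Poisson summation gives $p(t)=1-\frac23t$. So $b_3=b_4=0$, that is,
\[
15\cdot\frac49+\frac56\alpha_2=0,\qquad165\cdot\frac49+\frac56\beta_2=0 .
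\]
Hence $\alpha_2=-8$ and $\beta_2=-88$.

\medskip
\noindent\underline{Proof of Step I\!I}. On $S^3\times\Sigma$ take $u=u_1u_2$, where $u_1$ and $u_2$ are real eigenfunctions on $S^3$ and $\Sigma$ with eigenvalues $\lambda$ and $\mu$. We apply $[\,\cdot\,]_2$ to (\ref{ansatz4}). We will see that both sides are polynomials in $(\lambda,\mu)$. Each of $\lambda$ and $\mu$ takes infinitely many values independently, so the two polynomials are equal. We may therefore evaluate them at $(\lambda,\mu)=(8,-8)$.

We begin with the right side. A dot denotes the derivative at $\varepsilon=0$. Apart from $\beta_4\int|Q|^2$, every term has the form $\int\kappa\Phi$, where $\Phi$ is a natural scalar vanishing on $S^3\times\Sigma$. Indeed, $\Phi$ is a combination of $\kappa^3$, $\kappa|A|^2$, $\tr A^3$ and the divergence of a natural vector field. The coefficient of $\varepsilon^2$ in such a term is $\int\dot\kappa\dot\Phi$. By (\ref{confP}), $\dot\kappa=\frac13(\lambda+\mu)u$. Also $\dot\Phi$ is a polynomial in $(\lambda,\mu)$ times $u$, because every invariant differential operator on $S^3\times H^3$ is a polynomial in the Laplacians of the two factors. So these terms give polynomials that vanish when $\lambda+\mu=0$.

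On $S^3\times\Sigma$ we have $A=\frac12\operatorname{diag}(I,-I)$ and $Q=0$. As an endomorphism, $\dot A=-(\nabla^2u)^\circ-2uA$. Let $\dot A_{11}$ and $\dot A_{22}$ be its diagonal blocks. Then
\[
A\dot A+\dot AA=\operatorname{diag}(\dot A_{11},-\dot A_{22}).
\]
Since $\tr\dot A=0$, these two blocks have equal traces. Hence
\[
\dot Q=\operatorname{diag}\left(-u_2(\nabla^2u_1)^\circ,\ u_1(\nabla^2u_2)^\circ\right),
\]
where the traceless parts are taken in the factors. Bochner's formula on each factor gives
\[
\Big[\int|Q|^2\Big]_2=\frac23\left(\lambda(\lambda-3)+\mu(\mu+3)\right).
\]
So at $(8,-8)$ the right side equals $\frac{160}3\beta_4$.

For the left side we use lemma \ref{hessian}. The mean of $u$ over the points at distances $(r,\varrho)$ from $x$ is $\varphi_\lambda(r)\psi_\mu(\varrho)u(x)$, where
\[
\varphi_\lambda(r)=\frac{\sin(\sqrt{\lambda+1}\,r)}{\sqrt{\lambda+1}\,\sin r},\qquad\psi_\mu(\varrho)=\frac{\sin(\sqrt{\mu-1}\,\varrho)}{\sqrt{\mu-1}\,\sinh\varrho}.
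\]
Only a neighborhood of the diagonal contributes to the expansion of $T(t)$. There the factors $(r/\sin r)^2(\varrho/\sinh\varrho)^2$ from the two kernels (\ref{kernel}) turn the volume element into the Euclidean one. The two Gaussians combine into $(4\pi t)^{-3}$ times the Euclidean heat kernel at time $\tau=s(1-s)t$.

For an even function $f$, let $E_\tau f$ be the formal series in $\tau$ given by the mean of $f(|x|)$ against the heat kernel of $\mathbb R^3$ at time $\tau$. Then
\[
\sum_kT_kt^k=\int_0^1(E_\tau\varphi_\lambda)(E_\tau\psi_\mu)\,ds .
\]
The Taylor coefficients of $\varphi_\lambda$ and $\psi_\mu$ are polynomials in $\lambda$ and $\mu$. So $T_4$ is a polynomial in $(\lambda,\mu)$, as claimed.

Now $\varphi_8(r)=\frac13(1+2\cos2r)$ and $\psi_{-8}(\varrho)=\varphi_8(i\varrho)$. Since $E_\tau\cos(ar)=(1-2a^2\tau)e^{-a^2\tau}$, we get
\[
(E_\tau\varphi_8)(E_\tau\psi_{-8})=\frac19\left(1+2(1-8\tau)e^{-4\tau}\right)\left(1+2(1+8\tau)e^{4\tau}\right).
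\]
The coefficient of $\tau^4$ is $\frac49\left(\frac{4^4}{24}+\frac{8\cdot4^3}6\right)=\frac{128}3$, and $\int_0^1s^4(1-s)^4ds=\frac1{630}$. So $T_4=\frac{64}{945}$. As $p_4=0$, the left side equals $4725\cdot4T_4=1280$. Hence $\beta_4=24$.

\medskip
\noindent\underline{Proof of Step I\!I\!I}. On $S^1\times S^5$ let $\sigma\in\mathbb R/2\pi\mathbb Z$ be arc length on the circle, and take $u=\cos2\sigma$. The Euclidean heat kernel in the variable $\sigma$ gives
\[
\sum_kT_kt^k=\Big(1-\frac23t\Big)\int_0^1e^{-4s(1-s)t}ds=\Big(1-\frac23t\Big)\sum_{k\ge0}\frac{(-4)^kk!}{(2k+1)!}t^k .
\]
So $T_4=\frac{16}{945}+\frac23\cdot\frac8{105}=\frac{64}{945}$. As $p_4=0$, lemma \ref{hessian} gives
\begin{equation}\label{cyl}
[189\,b_3]_2=0,\qquad[4725\,b_4]_2=1280 .
\end{equation}

Put $v=\varepsilon u$, so that $v''=-4v$. The Schouten tensor of the product is $\frac12\operatorname{diag}(-1,1,\dots,1)$. By (\ref{confP}), the metric $e^{2v}g$ has
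\[
\kappa=e^{-2v}q,\qquad A=e^{-2v}m\operatorname{diag}(-5,1,\dots,1),
\]
where
\[
q=\frac23\left(1+2v-v'^2\right),\qquad m=\frac16\left(1-4v-v'^2\right).
\]
It follows that
\[
|A|^2=30e^{-4v}m^2,\qquad N=e^{-2v}(q-4m)A=4ve^{-2v}A .
\]
Note that $\nabla\kappa=O(\varepsilon^2)$, while every natural vector field is $O(\varepsilon)$. So the negligible integrals are $O(\varepsilon^3)$.

The following table lists each integrand, its density with respect to the product volume form, and the value of $[\,\cdot\,]_2$. The last column uses $\int v=0$ and $\int v'^2=4\int v^2$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c}
\text{integrand}&\text{density}&[\,\cdot\,]_2\\ \hline
\kappa^3&q^3&0\\
\kappa|A|^2&30\,qm^2&-20/3\\
\langle N,A\rangle&120\,vm^2&-80/3\\ \hline
\kappa^4&e^{-2v}q^4&-32/27\\
\kappa^2|A|^2&30\,e^{-2v}q^2m^2&-20/3\\
\kappa\langle N,A\rangle&120\,e^{-2v}vqm^2&-160/9\\
|N|^2&480\,e^{-2v}v^2m^2&40/3
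\end{array}
\]
Together with (\ref{cyl}) and the first two steps, this gives
\[
0=8\cdot\frac{20}3-\frac{80}3\alpha_3,\qquad1280=-165\cdot\frac{32}{27}+88\cdot\frac{20}3-\frac{160}9\beta_3+24\cdot\frac{40}3 .
\]
Hence $\alpha_3=2$ and $\beta_3=-32$.
\end{proof}

\begin{remark}
The space $S^4\times H^2$ was not used above, so it gives a check on Step I. Its heat series is
\[
p(t)=\Big(1-\frac{t^2}{15}-\frac{8t^3}{315}-\frac{t^4}{105}+\cdots\Big)\Big(1-\frac t3+\frac{t^2}{15}-\frac{4t^3}{315}+\frac{t^4}{315}+\cdots\Big).
\]
So $189\,p_3=-3$ and $4725\,p_4=-11$. This agrees with proposition \ref{coeff} for $\kappa=\frac13$, $|A|^2=\frac43$ and $N=0$.
\end{remark}

\end{document}
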